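\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\kind}{\mathfrak k}
\newcommand{\tTheta}{\widetilde\Theta}
\newcommand{\Dn}{\Delta_{\operatorname{nuc}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Adj}{Adj}
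\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dom}{dom}

\title[KEP for reduced group C$^*$-algebras]{Kirchberg's Embedding Problem fails for reduced group C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A full group C$^*$-algebra was recently shown not to embed into an ultrapower of the Cuntz algebra $\Ot$, settling Kirchberg's Embedding Problem. We prove that the problem also has a negative answer for reduced group C$^*$-algebras. There is a finitely presented group $G$ such that $C^*_r(G)$ is simple, has a unique trace, and admits no nonzero $*$-homomorphism into any ultraproduct of exact C$^*$-algebras. In fact, $C^*_r(G)$ does not have good nuclear witnesses. The proof rests on an embedding theorem with no exactness hypothesis: every separable subalgebra of the uniform Roe algebra of a bounded degree graph that grows polynomially from a base point embeds into $C^*_r(G)\otimes\Ot$ for some finitely generated group $G$.
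\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Kirchberg and Phillips \cite{KP}, the separable C$^*$-algebras that embed into the Cuntz algebra $\Ot$ are precisely the exact ones. The norm ultrapower $\Ot^\omega$ has many more separable subalgebras, including the cone over any separable C$^*$-algebra, and \emph{Kirchberg's Embedding Problem} (KEP) asks whether it contains them all. Goldbring and Sinclair \cite{GoS} showed that this amounts to asking that every C$^*$-algebra have \emph{good nuclear witnesses}, a local and approximate form of nuclearity. They singled out the case of reduced group C$^*$-algebras, where they compared the existence of such witnesses with soficity of the group.

KEP has now been answered negatively by OpenAI \cite{O1}. The counterexample is the full C$^*$-algebra of $\Z[1/2]^3\rtimes(\SL_3(\Z)\times\Z)$. That algebra contains a proper isometry, so it does not embed into any reduced group C$^*$-algebra. Moreover the group is exact, so its reduced C$^*$-algebra embeds into $\Ot$ itself. To our knowledge, it has remained open whether $C^*_r(G)$ embeds into $\Ot^\omega$ for every countable group $G$.

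Our main result (Theorem \ref{main}) is that it does not:
\begin{quote}
\emph{There is a finitely presented group $G$ such that $C^*_r(G)$ is simple, has a unique trace, and does not have good nuclear witnesses. Every $*$-homomorphism from $C^*_r(G)$ into an ultraproduct of exact C$^*$-algebras is zero.}
\end{quote}

The proof has two independent parts. In the second section we construct a bounded degree graph of polynomial growth whose uniform Roe algebra does not have good nuclear witnesses (Theorem \ref{obstruction}). Growth is measured from a fixed vertex, so such a graph may contain expanders. As in \cite{O1}, property (T) forces any approximate model to contain an infinite chain of finite-dimensional representations, which approximate nuclearity forbids. In \cite{O1} each link of the chain is an induction from a subgroup of index eight. Here we add a counter that must run through a full cycle between two inductions, and we show that approximate models cannot avoid the induction when the counter reaches zero. This makes the growth polynomial.

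The third section contains the main construction. We show that every separable subalgebra of the uniform Roe algebra of such a graph embeds into $C^*_r(G)\otimes\Ot$ for a finitely generated group $G$ (Theorem \ref{embedding}). Each vertex of the graph is replaced by an expander, and a cover of the resulting graph is placed in the Cayley graph of a small cancellation group $H$. A linear subshift over $H$ marks some of the expanders, and $G$ is the semidirect product of the dual group of this subshift with $H$. The expanders over the $n$th sphere of the graph are marked with probability proportional to $2^{-n}$. The partial isometries between consecutive spheres therefore come in pairs, and the two generators of $\Ot$ assemble each pair into one operator.

The fourth section combines the two parts and lists some questions. Two probabilistic lemmas are proved in an appendix.

Several of the tools have a history. The use of property (T) against exactness goes back to Wassermann \cite{Wa}, and Subsection \ref{propT} adapts the arguments of \cite{O1}. Groups containing expanders are due to Gromov \cite{Gr}, and our labelling lemma is a variant of Osajda's \cite{Os}. Spectral projections attached to expanders were used in \cite{HLS}, and linear subshifts were used to prescribe spectral data of group ring elements by Austin \cite{Au}. The closest precedents for Section \ref{embsec} are the projections of irrational trace in reduced group C$^*$-algebras constructed in \cite{O2} and \cite{Yu}, and we claim no novelty for the idea of obtaining a projection in $C^*_r(G)$ from expanders. What we add is a way of linking infinitely many expanders by finitely many partial isometries, so that the corner contains, after tensoring with $\Ot$, a prescribed algebra.

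Throughout, $\omega$ is a nonprincipal ultrafilter on $\N$, and ``almost all'' refers to $\omega$. Tensor products are minimal, embeddings need not be unital, and logarithms are to base $2$.

\section{Good nuclear witnesses and uniform Roe algebras}\label{obssec}

\subsection{General properties}

For a finite tuple $a=(a_i)$ of operators on a Hilbert space $\cH$, put
$$\Dn(a):=\inf\max_i\|\psi(\phi(a_i))-a_i\|,$$
the infimum being over all $d$ and all completely positive contractions $\phi:\B(\cH)\to M_d$ and $\psi:M_d\to\B(\cH)$. This is a $2$-Lipschitz function of $a$.

\begin{df}[{\cite[Section 3.2]{GoS}}]
A C$^*$-algebra $A$ has \emph{good nuclear witnesses} if, for every finite tuple $a$ from $A$, there are tuples $a^{(j)}$ of Hilbert space operators such that $\Dn(a^{(j)})\to0$ and $\|p(a^{(j)})\|\to\|p(a)\|$ for every $*$-polynomial $p$ without constant term.
\end{df}

In \cite{GoS} constant terms are allowed. Omitting them can only weaken the condition, and hence strengthen our results.

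\begin{lemma}\label{gnw}
\
\begin{enumerate}
\item A separable C$^*$-algebra $A$ has good nuclear witnesses if and only if there is an embedding $\theta:A\to\prod_\omega\B(\cH_j)$ such that $\lim_\omega\Dn(a^{(j)})=0$ whenever $a$ is a finite tuple from $A$ and $(a^{(j)})$ represents $\theta(a)$.
\item Every subalgebra of an ultraproduct of exact C$^*$-algebras has good nuclear witnesses.
\item If $A$ is separable and has good nuclear witnesses, then so does every subalgebra of $A\otimes\Ot$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given witnesses for the initial segments of a dense sequence in $A$, a diagonal argument produces $\theta$. The condition on $\Dn$ extends to all tuples because $\Dn$ is Lipschitz. For the converse, pass to a suitable subsequence of $(a^{(j)})$.

(2) Faithful representations of exact C$^*$-algebras are nuclear maps \cite{BO}. By Arveson's extension theorem, $\Dn$ vanishes on their images.

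(3) Take $\theta$ as in (1) and let $\Ot\subseteq\B(\cH)$. Since $\Ot$ is nuclear, $\theta$ induces a $*$-homomorphism $A\otimes\Ot\to\prod_\omega\B(\cH_j\otimes\cH)$. It kills no nonzero elementary tensor, so it is injective. For tuples from the algebraic tensor product, the condition in (1) follows by tensoring the matrix factorizations for $\theta$ with those for $\Ot$ and applying Arveson's theorem. Finally, having good nuclear witnesses passes to subalgebras.
\end{proof}

\subsection{A graph of polynomial growth}\label{example}

Let $\Omega$ be a connected graph of bounded degree. Its \emph{uniform Roe algebra} $C^*_u(\Omega)$ is the norm closure of the operators of finite propagation on $\ell^2(\Omega)$. We say that $\Omega$ has \emph{polynomial growth} if, for some vertex $o$, the size of the ball $B(o,n)$ is bounded by a polynomial in $n$. No uniformity in $o$ is required.

Let $\T=\mathbb R/\Z$. We write elements of $\T^3$ as rows and elements of $\Z^3$ as columns. For $n\geq2$, put
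$$\Omega_n:=\{(x,(n+1)x)\ :\ x\in\T^3\text{ has order }2^{\lfloor\log n\rfloor}\},\qquad \Omega:=\bigcup_{n\geq2}\Omega_n.$$
The sets $\Omega_n$ are distinct orbits of $\SL_3(\Z)$, with $|\Omega_n|\leq n^3$ and $|\Omega_n|\to\infty$. Set $c(n):=2$ if $n+1$ is a power of $2$, and $c(n):=1$ otherwise. Then
$$Z:=\{(x,y)\in\Omega\ :\ y=0\}=\bigcup_{c(n)=2}\Omega_n.$$
The coordinate $y$ is the counter mentioned in the introduction.

For $c=c(n)$, the map $b_c(x,y):=(cx,y-x)$ sends $\Omega_{n+1}$ onto $\Omega_n$ with fibres of size $c^3$. Join each point of $\Omega_{n+1}$ to its image under this map, and join each point of $\Omega$ to its images under the elementary matrices $1\pm E_{ij}$. This makes $\Omega$ a connected graph of bounded degree and polynomial growth.

The group $\Gamma:=(\Z^3\oplus\Z^3)\rtimes\SL_3(\Z)$ has property (T) \cite[Proposition 1.1]{dC}. It is represented on $\ell^2(\Omega)$ by
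$$u(v,w,g)\,\delta_{(xg,\,yg)}:=e^{2\pi i(xv+yw)}\delta_{(x,y)}.$$
The subrepresentation $\pi_n$ on $\ell^2(\Omega_n)$ is irreducible, because characters separate the points of $\Omega_n$ and $\SL_3(\Z)$ is transitive on it. We write $\bar\pi_n$ for its entrywise complex conjugate.

For $c=c(n)$, define an isometry $T_n:\ell^2(\Omega_n)\to\ell^2(\Omega_{n+1})$ by $T_n\xi:=c^{-3/2}\,\xi\circ b_c$. Let $\alpha_c$ be the injective endomorphism $(v,w,g)\mapsto(cv-w,w,g)$ of $\Gamma$. The set $R_c:=\{(v,0,1):v\in\{0,\dots,c-1\}^3\}$ is a transversal for $\Gamma/\alpha_c(\Gamma)$, and
\begin{align}
\pi_{n+1}(\alpha_c(\gamma))\,T_n&=T_n\,\pi_n(\gamma)&&(\gamma\in\Gamma),\label{intertwine}\\
T_n^*\,\pi_{n+1}(\rho^{-1}\rho')\,T_n&=0&&(\rho\neq\rho'\in R_c).\label{orth}
\end{align}
The second identity holds because, for $v\notin2\Z^3$, the character $x\mapsto e^{2\pi ixv}$ sums to zero over each coset of $(\frac12\Z/\Z)^3$. Put $V_c:=\bigoplus_{c(n)=c}T_n$, so that $V_2^*V_2=1_Z$ and $V_1^*V_1=1-1_Z$.

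For $y\in\T^3$, let $\hat y$ be its representative in $(-\frac12,\frac12]^3$. For $f\in C(\mathbb{RP}^2)$, define $\tilde f\in\ell^\infty(\Omega)$ by $\tilde f(x,y):=f([\hat y])$ off $Z$ and $\tilde f:=0$ on $Z$.

\begin{df}
Let $A_0$ be the separable subalgebra of $C^*_u(\Omega)$ generated by $u(\Gamma)$, $V_1$, $V_2$, and the functions $\tilde f$. Let $\mathcal D:=A_0\cap\ell^\infty(\Omega)$.
\end{df}

The next lemma says that invariant states can tell when the counter is zero.

\begin{lemma}\label{test}
Suppose that $\varphi$ is an $\SL_3(\Z)$-invariant state on $\mathcal D$ such that $\varphi(u(0,w,1))=1$ for all $w\in\Z^3$. Then $\varphi(1_Z)=1$.
\end{lemma}

\begin{proof}
The function $h:=\sum_{i=1}^3|1-u(0,e_i,1)|^2$ satisfies $\varphi(h)=0$. Fix $g\in\SL_3(\Z)$ and $f\in C(\mathbb{RP}^2)$, and let $f_g([y]):=f([yg])$. The bounded function $\tilde f(xg,yg)-\tilde f_g(x,y)$ vanishes when $y$ is near $0$, so its modulus is dominated by a multiple of $h$. Hence $f\mapsto\varphi(\tilde f)$ is an invariant finite measure on $\mathbb{RP}^2$, of total mass $1-\varphi(1_Z)$.

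By Poincar\'e recurrence for the matrices $1+E_{ij}$, this measure is concentrated on each of the three lines $\{y_i=0\}$. These lines have no common point, so the measure is zero.
\end{proof}

\subsection{Connection with property (T)}\label{propT}

Fix a finite symmetric generating set $S$ of $\Gamma$ containing the identity. The following is a form of the estimate used in \cite{O1}.

\begin{lemma}\label{kappa}
There is $\kappa<1$ with the following properties.
\begin{enumerate}
\item If a unitary representation $\sigma$ of $\Gamma$ has no nonzero invariant vector, then $\|\frac1{|S|}\sum_{s\in S}\sigma(s)\|\leq\kappa$.
\item If $(y_s)_{s\in S}$ are contractions in $M_d$ and $|\Omega_n|\geq2d$, then
$$\Big\|\frac1{|S|}\sum_{s\in S}y_s\otimes\bar\pi_n(s)\Big\|\leq\kappa.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is property (T). Suppose that there is a sequence of choices of $d$, $n$, and $(y_s)$ as in (2) along which the norm tends to $1$. Suppressing the index, we get unit vectors $\zeta,\zeta'$ with $(y_s\otimes\bar\pi_n(s))\zeta-\zeta'\to0$ for each $s\in S$. Since $y_s$ is a contraction, also $(y_s^*y_s\otimes1)\zeta-\zeta\to0$.

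Let $\varrho$ and $\varrho'$ be the density matrices of the states that $\zeta$ and $\zeta'$ induce on $\B(\ell^2(\Omega_n))$. Then $\|\bar\pi_n(s)\varrho\bar\pi_n(s)^*-\varrho'\|_1\to0$ for all $s\in S$, including $s=1$. By the Powers--St\o rmer inequality, the Hilbert--Schmidt unit vectors $\varrho^{1/2}$ are asymptotically invariant under conjugation by $\bar\pi_n(S)$. By (1) and Schur's lemma, their distance from the scalars tends to $0$. But $\varrho^{1/2}$ has rank at most $d\leq|\Omega_n|/2$, so this distance is at least $1/\sqrt2$.
\end{proof}

\begin{thm}\label{obstruction}
The algebra $A_0$ does not have good nuclear witnesses.
\end{thm}

\begin{proof}
Suppose that $\theta:A_0\to\prod_\omega\B(\cH_j)$ is as in Lemma \ref{gnw}(1). We can represent $\theta(u(s))$, for $s\in S$, by operators $u_j(s)=\psi_j(y_{j,s})$, where the $y_{j,s}$ are contractions in some $M_{d_j}$ and $\psi_j$ is a completely positive contraction. Say that \emph{$j$ detects $n$} if
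$$\Big\|\frac1{|S|}\sum_{s\in S}u_j(s)\otimes\bar\pi_n(s)\Big\|>\frac{1+\kappa}2.$$
By Lemma \ref{kappa}(2), each $j$ detects only finitely many $n$. Almost all $j$ detect $2$, because $\theta$ is completely isometric and $u\otimes\bar\pi_2$ has a nonzero invariant vector. The following claim thus gives a contradiction.

\medskip
\noindent\textbf{Claim:} Almost all $j$ have the property that, for every $n$, if $j$ detects $n$ then $j$ detects $n+1$.

\medskip
\noindent\textbf{Proof of Claim:} Otherwise there are $n_j$ such that almost all $j$ detect $n_j$ but not $n_j+1$. Let $c$ be the value of $c(n_j)$ for almost all $j$. On the Hilbert space ultraproduct $\prod_\omega\cH_j\otimes\ell^2(\Omega_{n_j})$, let $\theta$ act on the first factor and $\bar\pi:=(\bar\pi_{n_j})_j$ on the second. Then $\sigma(\gamma):=\theta(u(\gamma))\bar\pi(\gamma)$ is a unitary representation of $\Gamma$ on the range of $\theta(1)$. Define $\sigma'$ in the same way from the sequence $(n_j+1)$. By Lemma \ref{kappa}(1), $\sigma$ has an invariant unit vector $\xi$. On the other hand, $\sigma'$ has none, since the average of $\sigma'$ over $S$ has norm less than $1$.

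Define two states on $\mathcal D$ by
$$\varphi(f):=\langle\theta(f)\xi,\xi\rangle,\qquad\varphi'(f):=\langle(1\otimes f|_{\Omega_{n_j}})_j\,\xi,\xi\rangle.$$
Both are $\SL_3(\Z)$-invariant because $\xi$ is. We use them to check that $\theta(V_c)\xi\neq0$.

If $c=2$, then $\bar\pi(0,w,1)=1$, so $\theta(u(0,w,1))\xi=\xi$ for all $w$. Lemma \ref{test} gives $\|\theta(V_2)\xi\|^2=\varphi(1_Z)=1$.

If $c=1$ and $\theta(V_1)\xi=0$, then $\theta(1_Z)\xi=\xi$. Hence $\xi$ is fixed by every $\theta(u(0,w,1))$, and therefore by every $\bar\pi(0,w,1)$. Lemma \ref{test} gives $\varphi'(1_Z)=1$. This is impossible, since $\Omega_{n_j}$ is disjoint from $Z$ for almost all $j$.

The vector $\eta:=(1\otimes T_{n_j})_j\,\theta(V_c)\xi$ is therefore nonzero. The matrices $T_n$ are real, so \eqref{intertwine} and \eqref{orth} also hold for the conjugate representations. By \eqref{intertwine}, applied in both factors, $\eta$ is fixed by $\sigma'(\alpha_c(\Gamma))$. By \eqref{orth}, applied in the second factor, the vectors $\sigma'(\rho)\eta$ with $\rho\in R_c$ are pairwise orthogonal. Their sum is a nonzero invariant vector for $\sigma'$, a contradiction.
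\end{proof}

\section{Embeddings into $C^*_r(G)\otimes\Ot$}\label{embsec}

\subsection{General remarks}\label{reduction}

This section is independent of the previous one and is devoted to the following theorem.

\begin{thm}\label{embedding}
Let $\Omega$ be a connected graph of bounded degree and polynomial growth, and let $A$ be a separable C$^*$-subalgebra of $C^*_u(\Omega)$. Then there is a finitely generated group $G$ such that $A$ embeds into $C^*_r(G)\otimes\Ot$.
\end{thm}

We identify a partial bijection of a set with the corresponding partial isometry on its $\ell^2$ space. By a \emph{layered system} we mean a set $\Omega=\bigsqcup_{n\geq2}\Omega_n$ together with a finite family $\cT$ of partial bijections of $\Omega$ such that:
\begin{itemize}
\item $|\Omega_n|\leq n^a$ for some constant $a$;
\item each $t\in\cT$ is either \emph{horizontal}, meaning that it preserves the index $n$, or \emph{vertical}, meaning that it raises $n$ by $1$;
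\item the graph with edges $\{p,tp\}$ is connected, and some $t\in\cT$ is the identity map of a single point.
\end{itemize}
The last condition implies that $C^*(\cT)$ contains the compact operators, and so is irreducible.

It is enough to prove Theorem \ref{embedding} for the algebras $C^*(\cT)$. Indeed, $A$ lies in the algebra generated by the indicator functions of countably many sets $E_0,E_1,\dots$ and finitely many partial bijections $t$ that move points along edges. On $\Omega\times\{0,1,2,\dots\}$, put $(p,i)$ in layer $2+d(o,p)+i$. Consider the maps $t\times\operatorname{id}$, the shift in the second coordinate, the identity map of $\{(p,i):p\in E_i\}$, and the identity map of a point. These generate an algebra containing $A\otimes e_{00}$. Splitting each map according to the change of layer, and inverting the parts that lower the layer, gives a layered system.

From now on we fix a layered system $(\Omega,\cT)$. Shifting the indices upward changes neither $a$ nor $\cT$. We may therefore assume that $\Omega_n=\emptyset$ for $n<n_0$, where $n_0$ is as large as we wish. \emph{All other constants below are independent of $n_0$, which is chosen last.}

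\subsection{A labelled graph}\label{graph}

Put $D:=400$. Fix elements $a_1,\dots,a_{200},b_1,b_2,\dots$ of $\SL_2(\Z)$ that freely generate a free group. The $a_i$ generate a Zariski dense subgroup, so we have the following.

\begin{fact}[Bourgain--Gamburd \cite{BG}]\label{BG}
There are a prime $q$ and $\eta>0$ such that, for all large $j$, the Cayley graph of $\SL_2(\Z/q^j\Z)$ with respect to the $a_i^{\pm1}$ is connected and has second largest eigenvalue at most $D-\eta$.
\end{fact}

Choose distinct members of the sequence $b_1,b_2,\dots$ and name them $b_t$, for horizontal $t\in\cT$, and $b_{t,\beta,i}$, for vertical $t\in\cT$, $\beta\in\F_2$, and $1\leq i\leq q^3$. These finitely many elements and the $a_i$ are called \emph{types}. Let $\nu$ be twice the number of types, and let $M-1$ be the largest operator norm of a type or its inverse. Fix an integer $N\geq6\log M$ and put
$$j(n):=\lceil N\log n\rceil,\qquad X_n:=\SL_2(\Z/q^{j(n)}\Z),\qquad r(n):=\Big\lceil\frac{\log n}{100\nu}\Big\rceil.$$
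For $n\geq n_0$, the reduction map $x\mapsto\bar x$ from $X_{n+1}$ onto $X_n$ has fibres of size $d_n\in\{1,q^3\}$. Number the points of each fibre from $1$ to $d_n$, and let $\iota(x)$ be the number of $x$.

We define an oriented graph $\Theta$. Its vertices of \emph{level} $n$ are the pairs $(p,x)\in\Omega_n\times X_n$. For each $p\in\Omega_n$ it has the following edges.
\begin{itemize}
\item For $x\in X_n$ and each $i$, there is a \emph{cluster edge} $(p,x)\to(p,xa_i)$ of type $a_i$.
\item For $x\in X_n$ and horizontal $t$ with $p\in\dom t$, there is an edge $(p,x)\to(tp,xb_t)$ of type $b_t$. Its \emph{kind} is $t$.
\item For $x\in X_{n+1}$, $\beta\in\F_2$, and vertical $t$ with $p\in\dom t$, there is an edge $(p,\bar xb^{-1})\to(tp,x)$ of type $b:=b_{t,\beta,\iota(x)}$. Its \emph{kind} is $(t,\beta)$, and we call it a vertical edge with \emph{digit} $\beta$.
\end{itemize}
The set $\{p\}\times X_n$ together with its cluster edges is called a \emph{cluster}. The graph $\Theta$ is connected, and it has at most $n^{a'}$ vertices of level $n$ for some constant $a'$. Every vertex has at most one incoming and at most one outgoing edge of each type. For a vertex $x$ of level $n$, we write $r(x):=r(n)$.

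Paths may traverse edges in either direction, and an edge traversed backward contributes the inverse of its type or label. A path is \emph{reduced} if it does not backtrack.

\begin{lemma}\label{girth}
Let $x$ be a vertex of level $n$.
\begin{enumerate}
\item Every nontrivial reduced path from $x$ to $x$ has length at least $3\log n$, and $3\log n\geq100\,r(x)$.
\item The ball $B(x,6r(x))$ has at most $\sqrt n$ vertices. Each of its vertices $y$ has level at least $n/2$ and satisfies $|r(y)-r(x)|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be the length of a path as in (1). As $n_0$ is large, we may assume that $\ell<n/2$, so that the lowest level $n'$ on the path is at least $n/2$. The types along the path form a nonempty reduced word. It represents a matrix $g\neq1$ with $g\equiv1\pmod{q^{j(n')}}$. Hence $M^\ell\geq\|g-1\|\geq(n/2)^N$, and so $\ell\geq6\log(n/2)\geq3\log n$. The remaining assertions hold for large $n_0$ because degrees are at most $\nu$ and an edge changes the level by at most $1$.
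\end{proof}

We need two further pieces of data on $\Theta$. Their existence is proved in Appendix \ref{app}.

\begin{lemma}\label{labels}
There are a constant $Q$ and a colouring of the edges of $\Theta$ by $Q$ colours with the following property. Label each edge by the pair consisting of its type and its colour. Then the label of a reduced path of length $r(x)$ starting at $x$ is not the label of any path starting at another vertex.
\end{lemma}

Let $L$ be the finite set of pairs (type, colour). A letter of $L\cup L^{-1}$ is a \emph{cluster letter} if its type is some $a_i^{\pm1}$. Let $\cS$ be the collection of subsets of $L\cup L^{-1}$ that contain at most $D$ cluster letters. Fix a finite $\F_2$-vector space $W$ with $|W|\geq4D^2|\cS|$, and identify $\cS$ with an arbitrary subset of $W$.

For a vertex $x$ and $\beta\in\F_2$, let $\st_\beta(x)\in\cS$ be the set of labels of the paths of length one starting at $x$, \emph{omitting} the vertical edges with digit different from $\beta$ that go up from $x$.

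\begin{lemma}\label{codes}
One can assign to each vertex $x$, of level $n$ say, a linear map $\chi_x:\prod_{i\geq1}\F_2\to W$ that depends only on the first $n$ coordinates, so that the following hold.
\begin{enumerate}
\item If $x$ has level $n$, then every function $B(x,6r(x))\to W$ has the form $y\mapsto\chi_y(z)$ for some $z$ supported on the first $\lfloor n/2\rfloor$ coordinates.
\item Suppose that $(z_1,\dots,z_n)\neq0$ and $\beta\in\F_2$. Then every connected set of $n$ vertices in a cluster of level $n$ contains a vertex $x$ with $\st_\beta(x)+\chi_x(z)\notin\cS$.
\end{enumerate}
\end{lemma}

We now pass to a cover. Let $K:=\bigoplus_{i\geq1}\F_2$, with standard basis $(e_i)$. Make $\Theta\times K$ a labelled graph by lifting each edge $x\to y$ to the edges $(x,k)\to(y,k')$. Here $k':=k+\beta e_{n+1}$ for a vertical edge with digit $\beta$ from level $n$ to level $n+1$, and $k':=k$ for all other edges. Fix a vertex $x_0$ of $\Theta$ and let $\tTheta$ be the component of $(x_0,0)$.

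The projection $\tTheta\to\Theta$ is a covering. The translations by elements of $K$ that preserve $\tTheta$ are label-preserving automorphisms, and they act transitively on each fibre. Levels, the function $r$, and clusters all lift to $\tTheta$. We denote the cluster $\{p\}\times X_n\times\{k\}$ by $[p,k]$.

For $z\in\prod_{i\geq1}\F_2$, define a $W$-valued function on the vertices of $\tTheta$ by
\begin{equation}\label{mu}
\mu_z(x,k):=\st_\beta(x)+\chi_x(z+k),\qquad\beta:=(z+k)_{n+1},
\end{equation}
where $n$ is the level of $x$. We call the functions $\mu_z$ \emph{codewords}. Since every map $\F_2\to W$ is affine, $z\mapsto\mu_z$ is affine and continuous. The codewords thus form a compact affine space, which is preserved by the translations of $\tTheta$.

By Lemma \ref{girth}, the ball of radius $6r(x)$ about a vertex $x$ of $\tTheta$ projects injectively into $\Theta$. If $x$ has level $n$, the digits $\beta$ in \eqref{mu} on this ball do not involve the first $\lfloor n/2\rfloor$ coordinates of $z$. Lemma \ref{codes}(1) therefore gives:
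\begin{equation}\label{free}
\text{every function $B(x,6r(x))\to W$ extends to a codeword.}
\end{equation}

\subsection{Small cancellation}

Let
$$H:=\langle L\mid\text{labels of closed paths in }\tTheta\rangle,$$
and let $\Cay(H)$ be its Cayley graph, with edges $h\to hs$ for $s\in L$. A \emph{chart} is a label-preserving graph map $f:\tTheta\to\Cay(H)$, and a \emph{copy} is the image of a chart.

Recall that a path in $\tTheta$ is a \emph{piece} if its label is also read along a second path, which is not its image under a label-preserving automorphism. By Lemma \ref{labels} and the transitivity of translations on fibres, a reduced piece starting at $x$ has length less than $r(x)$. By Lemma \ref{girth}(1), a piece contained in a simple closed path $\rho$ has length less than $|\rho|/100$. Thus $\tTheta$ satisfies the graphical small cancellation condition $Gr'(1/100)$ of \cite{GrS}.

\begin{fact}\label{sc}
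\
\begin{enumerate}
\item Every chart is an isometric embedding with convex image.
\item Let $\gamma$ be a nontrivial simple closed path in $\Cay(H)$, regarded as a path from a given base point to itself. Then there are a simple closed path $\rho$ in some copy and a common subpath $\sigma$ of $\gamma$ and $\rho$ with $|\sigma|>0.97|\rho|$. The base point is not an interior vertex of $\sigma$.
\end{enumerate}
\end{fact}

\begin{proof}
Item (1) is \cite[Lemma 2.15]{GrS}. Item (2) is Greendlinger's lemma, and we recall its derivation. By \cite[Lemma 2.4]{GrS}, $\gamma$ bounds a diagram whose faces are labelled by simple closed paths of $\tTheta$ and whose interior arcs are pieces. The diagram is a disc because $\gamma$ is simple. If it has one face, take $\sigma=\gamma$. Otherwise the curvature formula \cite[Lemma 2.14]{GrS} gives two faces, each with one exterior arc and at most three interior arcs. One of the two exterior arcs does not contain the base point in its interior, and we take it as $\sigma$.
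\end{proof}

In particular, $\Cay(H)$ has no loops or multiple edges. If the images of two charts $f,f'$ share a reduced path of length $r(x)$ starting at $f(x)$, then Lemma \ref{labels} shows that $f$ and $f'$ differ by a translation. So each copy $C$ has well-defined clusters and a well-defined function $r_C$ induced by $r$, and
\begin{equation}\label{overlap}
\text{if $C\neq C'$, a reduced path in $C\cap C'$ starting at $v$ has length $<r_C(v)$.}
\end{equation}

For each $v\in H$, put $|v|:=d(1,v)$ and fix a geodesic $\gamma_v$ from $1$ to $v$. We say that a copy $C$ \emph{carries} $v$ if $v\in C$ and $\gamma_v$ ends with a subpath of length $r_C(v)$ lying in $C$. By \eqref{overlap}, at most one copy carries a given vertex. The next lemma is in the spirit of the analysis of geodesics in \cite{AD} and \cite{ACGH}.

\begin{lemma}\label{geometry}
\
\begin{enumerate}
\item Suppose that $v\neq v'$ and $|v|=|v'|$. Let $\tau$ be either an edge from $v$ to $v'$, or a path of length two from $v$ to $v'$ whose midpoint is at distance $|v|+1$ from $1$. Then some copy contains $\tau$ and carries both $v$ and $v'$.
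\item Suppose that a copy $C$ contains $v$ but does not carry it. Then every $v'\in C$ with $|v'|\leq|v|$ satisfies $d(v,v')\leq6r_C(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that a geodesic subpath of a closed path $\rho$ has length at most $|\rho|/2$.

(1) Start at the last common vertex of $\gamma_v$ and $\gamma_{v'}$, follow $\gamma_v$ to $v$, follow $\tau$, and return along $\gamma_{v'}$. This is a simple closed path. Take $\rho$ and $\sigma$ from Fact \ref{sc}(2), with $\rho$ in a copy $C$. Write $\sigma=\sigma_1\sigma_2\sigma_3$ according to the three parts of the closed path. As $|\sigma_1|,|\sigma_3|\leq|\rho|/2$ and $|\rho|\geq100$, both $\sigma_1$ and $\sigma_3$ are longer than $0.47|\rho|-2\geq|\rho|/100$. So $\sigma$ contains $\tau$, and $C$ carries $v$ and $v'$ by Lemma \ref{girth}(1).

(2) Put $r:=r_C(v)$. Let $y$ and $y'$ be the first vertices of $\gamma_v$ and $\gamma_{v'}$ that lie in $C$. By convexity, $\gamma_v$ stays in $C$ after $y$, so $d(y,v)<r$ and $r_C(y)\leq2r$.

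We claim that $d(y,y')<2r$. Suppose that $y\neq y'$, and let $\tau\subseteq C$ be a geodesic between them. The segments $[1,y]$ and $[1,y']$, cut at their last common vertex, form a simple closed path together with $\tau$. Take $\rho$ and $\sigma=\sigma_1\sigma_2\sigma_3$ as before, with $\rho$ in a copy $C'$. No edge of $\sigma_1$ or $\sigma_3$ lies in $C$. So if $C'=C$, then $\sigma=\sigma_2$ is a geodesic longer than $|\rho|/2$, which is impossible. Thus $C'\neq C$, and $|\sigma_2|<|\rho|/100$ by \eqref{overlap}. It follows that $\sigma_1$ and $\sigma_3$ are both nontrivial, whence $\sigma_2=\tau$. Now \eqref{overlap} gives $|\tau|<r_C(y)\leq2r$, proving the claim.

Finally, $d(y',v')=|v'|-|y'|\leq|v|-|y|+d(y,y')<3r$. Hence $d(v,v')<r+2r+3r$.
\end{proof}

For a subgraph $\Sigma$ of $\Cay(H)$, let $\Adj(\Sigma)$ be its adjacency operator on $\ell^2(H)$.

\begin{lemma}\label{norm}
Suppose that $\Sigma\subseteq\Cay(H)$ has degrees at most $D$ and that $\|\Adj(\Sigma\cap C)\|\leq\lambda$ for every copy $C$. Then $\|\Adj(\Sigma)\|\leq2\sqrt D+3\lambda$.
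\end{lemma}

\begin{proof}
Call $v$ a \emph{lower neighbour} of $v'$ if they are adjacent in $\Cay(H)$ and $|v'|=|v|+1$. Write
$$\Adj(\Sigma)=J_0+J_1+J_1^*+J_2+J_2^*.$$
Here $J_0$ accounts for the edges of $\Sigma$ whose endpoints are equally far from $1$. The operators $J_1$ and $J_2$ account for the edges from a lower neighbour of $v'$ to $v'$, according as $v'$ has one lower neighbour or several.

The matrix $J_1$ has at most one nonzero entry in each row and at most $D$ in each column, so $\|J_1\|\leq\sqrt D$. By Lemma \ref{geometry}(1), each edge of $J_0$ lies in a copy that carries both of its endpoints. By the same lemma, if $v'$ has several lower neighbours, then a single copy carries all of them and contains the edges joining them to $v'$. Since a vertex is carried by at most one copy, each of $J_0$ and $J_2$ is a sum of blocks, indexed by the copies $C$, with disjoint sets of rows and disjoint sets of columns. The block of $C$ is dominated entrywise by $\Adj(\Sigma\cap C)$. Hence $\|J_0\|,\|J_2\|\leq\lambda$.
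\end{proof}

\subsection{Markings and the group $G$}\label{markings}

\begin{df}
A \emph{marking} is a function $m:H\to W$ such that $m\circ f$ is a codeword for every chart $f$. We write $\cM$ for the set of markings.
\end{df}

The set $\cM$ is closed in $W^H$ and invariant under the shift $(gm)(h):=m(g^{-1}h)$. Let $f_0$ be the chart with $f_0(x_0,0)=1$, and let $C_0$ be its image.

\begin{lemma}\label{exists}
There is a marking $m$ with $m\circ f_0=\mu_0$.
\end{lemma}

\begin{proof}
Enumerate $H$ in order of nondecreasing distance from $1$. We define $m$ one vertex at a time. We maintain the requirement that, on each copy, the part of $m$ defined so far extends to a codeword, and that on $C_0$ it extends to $\mu_0$.

Let $v$ be the next vertex. If a copy contains $v$ but does not carry it, then by Lemma \ref{geometry}(2) and \eqref{free} every value of $m(v)$ leaves an extension to a codeword on that copy. If $v\in C_0$, then $\gamma_v\subseteq C_0$ by convexity, so no other copy carries $v$, and we use the value prescribed by $\mu_0$. If $v\notin C_0$ and some copy carries $v$, we use the value of a codeword on that copy extending the previous choices. Otherwise we choose $m(v)$ arbitrarily. The set of codewords is compact, so the resulting function is a marking.
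\end{proof}

Thus $\cM$ is a nonempty closed invariant affine subspace of $W^H$. Consequently
$$((\cM-\cM)\times\{0\})\cup(\cM\times\{1\})$$
is a closed $H$-invariant subgroup of $W^H\times\F_2$. Let $V$ be its Pontryagin dual and define
$$G:=V\rtimes H.$$
As an $H$-module, $V$ is a quotient of $(\bigoplus_H\widehat W)\oplus\F_2$, so $G$ is finitely generated. The set $\cM\times\{1\}$ is clopen and invariant in $\widehat V$. Hence
$$B:=C(\cM)\rtimes_rH$$
is a direct summand of $C^*_r(G)\cong C(\widehat V)\rtimes_rH$. It remains to embed $C^*(\cT)$ into $B\otimes\Ot$.

For each marking $m$, there is a representation $\Pi_m$ of $B$ on $\ell^2(H)$ in which $F\in C(\cM)$ acts by $\delta_h\mapsto F(h^{-1}m)\delta_h$ and $g\in H$ acts by $\delta_h\mapsto\delta_{hg^{-1}}$. The direct sum of these representations is faithful.

Given $m$, call the edge $h\to hs$ \emph{selected} if $m(h)$ and $m(hs)$ both belong to $\cS$, $s\in m(h)$, and $s^{-1}\in m(hs)$. For $h=1$ this is a clopen condition on $m$. So for each $s\in L$ there is $E_s\in B$ such that, for all $m$,
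$$\Pi_m(E_s)\delta_h=\begin{cases}\delta_{hs}&\text{if the edge $h\to hs$ is selected,}\\0&\text{otherwise.}\end{cases}$$

For each marking $m$ and each copy $C$, fix a chart $f$ onto $C$ and a point $z$ with $m\circ f=\mu_z$. Call a cluster $f[p,k]$ of level $n$ \emph{valid} if the first $n$ coordinates of $z+k$ vanish. In that case, call $\beta:=(z+k)_{n+1}$ its \emph{digit}. By \eqref{mu}, the marking on a valid cluster with digit $\beta$ is given by $\st_\beta$. For a cluster $Y$, put $\xi_Y:=|Y|^{-1/2}1_Y\in\ell^2(H)$.

\begin{prop}\label{projection}
For every marking, distinct valid clusters are disjoint, and each is a valid cluster of only one copy. There is a projection $P\in B$ such that, for every marking $m$, the range of $\Pi_m(P)$ is the closed span of the vectors $\xi_Y$ with $Y$ valid.
\end{prop}

\begin{proof}
Let $J:=\sum(E_s+E_s^*)$, the sum being over the cluster letters $s\in L$. Fix $m$. Then $\Pi_m(J)=\Adj(\Sigma)$, where $\Sigma$ consists of the selected edges labelled by cluster letters. By the definition of $\cS$, this graph has degrees at most $D$.

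A valid cluster is a connected $D$-regular subgraph of $\Sigma$, so it is a component of $\Sigma$. Two valid clusters that meet are therefore equal as graphs. They then share arbitrarily long reduced paths, so they belong to the same copy by \eqref{overlap}. This proves the first assertion.

Let $\Sigma'$ be the union of the other components of $\Sigma$. Let $C$ be a copy and let $U$ be a component of $\Sigma'\cap C$ with at least one edge. Then $U$ lies in a cluster of $C$ that is not valid, of level $n$ say. Since $m$ takes values in $\cS$ on $U$, Lemma \ref{codes}(2) shows that $U$ has fewer than $n$ vertices.

Put $\ell:=\lceil\log n\rceil$. By Lemma \ref{girth}(1), $U$ has no cycle of length at most $2\ell$. So the number of closed walks of length $2\ell$ at a vertex of $U$ is at most the corresponding number in the $D$-regular tree, which is at most $(2\sqrt D)^{2\ell}$. Hence
$$\|\Adj(U)\|^{2\ell}\leq\operatorname{Tr}(\Adj(U)^{2\ell})\leq n(2\sqrt D)^{2\ell},$$
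and $\|\Adj(U)\|\leq3\sqrt D$. Lemma \ref{norm} now gives $\|\Adj(\Sigma')\|\leq11\sqrt D=220$.

Together with Fact \ref{BG}, this shows that the spectrum of $\Pi_m(J)$ lies in
$$[-D,\ \max(220,D-\eta)]\cup\{D\},$$
and that the eigenspace for $D$ is spanned by the $\xi_Y$ with $Y$ valid. The gap does not depend on $m$, so $P:=1_{\{D\}}(J)$ belongs to $B$.
\end{proof}

\subsection{The embedding}

For a kind $\kind$, let $E_\kind$ be the sum of the $E_s$ over the letters $s\in L$ whose type belongs to that kind. Fix a marking $m$ and a valid cluster $Y=f[p,k]$ of level $n$. Define
\begin{align*}
tY&:=f[tp,k]&&\text{if $t$ is horizontal and $p\in\dom t$,}\\
(t,\beta)Y&:=f[tp,k+\beta e_{n+1}]&&\text{if $t$ is vertical, $p\in\dom t$, and $Y$ has digit $\beta$.}
\end{align*}
In all other cases $\kind Y$ is undefined. When defined, $\kind Y$ is again valid, and the map $Y\mapsto\kind Y$ is injective.

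The marking on $Y$ lists no outgoing edge of kind $\kind$ when $\kind Y$ is undefined. When $\kind Y$ is defined, the outgoing edges of that kind which it lists are exactly the edges of the copy of that kind from $Y$ to $\kind Y$. The marking on $\kind Y$ lists their inverses, so they are selected. Each vertex of $\kind Y$ receives exactly one of them. Therefore $\Pi_m(E_\kind)1_Y=1_{\kind Y}$, where the right side is read as $0$ if $\kind Y$ is undefined.

Since $|\kind Y|/|Y|\in\{1,q^3\}$, the spectrum of $(E_\kind P)^*(E_\kind P)$ lies in $\{0,1,q^3\}$. So the partial isometry $v_\kind$ in the polar decomposition of $E_\kind P$ belongs to $PBP$, and
$$\Pi_m(v_\kind)\xi_Y=\xi_{\kind Y}.$$
Let $S_0,S_1$ be the generating isometries of $\Ot\subseteq\B(\cH)$. Define elements of $B\otimes\Ot$ by
$$\hat t:=\begin{cases}v_t\otimes1&\text{if $t$ is horizontal,}\\ v_{(t,0)}\otimes S_0+v_{(t,1)}\otimes S_1&\text{if $t$ is vertical.}\end{cases}$$

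\begin{proof}[Proof of Theorem \ref{embedding}]
We show that $t\mapsto\hat t$ extends to an embedding of $C^*(\cT)$. We work in the faithful representation $\bigoplus_m\Pi_m\otimes\operatorname{id}$. For a marking $m$ and a copy $C$, let $\mathcal E_{m,C}$ be the closed span of the vectors $\xi_Y\otimes\zeta$, where $Y$ is a valid cluster of $C$ and $\zeta\in\cH$. These spaces are mutually orthogonal and reduce every $\hat t$, and every $\hat t$ vanishes on the complement of their sum.

Fix $m$ and $C$, with the associated $f$ and $z$. Let $K_n$ be the set of $k\in K$ such that the first $n$ coordinates of $z+k$ vanish. For $k\in K_n$, put $\beta(k):=(z+k)_{n+1}$. The map $k\mapsto(k+\beta(k)e_{n+1},\beta(k))$ is a bijection from $K_n$ onto $K_{n+1}\times\F_2$. By the Cuntz relations,
$$U_n(\delta_k\otimes\zeta):=\delta_{k+\beta(k)e_{n+1}}\otimes S_{\beta(k)}\zeta$$
therefore defines a \emph{unitary} $U_n:\ell^2(K_n)\otimes\cH\to\ell^2(K_{n+1})\otimes\cH$. On the space
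$$\mathcal E:=\bigoplus_n\ell^2(\Omega_n)\otimes\ell^2(K_n)\otimes\cH,$$
let a horizontal $t$ act as $t\otimes1$, and let a vertical $t$ act as $t\otimes U_n$ on the $n$th summand. Identifying the spaces $\ell^2(K_n)\otimes\cH$ with one another by means of the $U_n$, we see that this defines a multiple of the identity representation of $C^*(\cT)$.

The vectors $\delta_p\otimes\delta_k\otimes\zeta$ for which $[p,k]$ lies in the component $\tTheta$ span a reducing subspace of $\mathcal E$. The map $\delta_p\otimes\delta_k\otimes\zeta\mapsto\xi_{f[p,k]}\otimes\zeta$ identifies this subspace with $\mathcal E_{m,C}$ and carries the action of $t$ to that of $\hat t$. Since $C^*(\cT)$ is irreducible, the $\hat t$ act on each $\mathcal E_{m,C}$ as a multiple, possibly zero, of its identity representation. For the marking of Lemma \ref{exists} we have $\mathcal E_{m,C_0}\neq0$, because the cluster of $C_0$ containing $1$ is valid. So $t\mapsto\hat t$ extends to an injective $*$-homomorphism.
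\end{proof}

\begin{rmk}
Each step up in $\Omega$ imposes just one more linear condition on $z$, which is what allows the two generators of $\Ot$ to compensate for it. Only $n$ bits are therefore available at level $n$. They must suffice for \eqref{free} on balls whose radius is long enough for a path to identify its starting vertex. This is the role of polynomial growth, and the reason for the counter in Subsection \ref{example}.
\end{rmk}

\section{Kirchberg's Embedding Problem for groups}

We can now prove the main result.

\begin{thm}\label{main}
There is a finitely presented group $G$ such that $C^*_r(G)$ is simple, has a unique tracial state, and does not have good nuclear witnesses. Every $*$-homomorphism from $C^*_r(G)$ into an ultraproduct of exact C$^*$-algebras is zero. In particular, $C^*_r(G)$ does not embed into $\Ot^\omega$.
\end{thm}

\begin{proof}
By Theorem \ref{embedding}, the algebra $A_0$ of Subsection \ref{example} embeds into $C^*_r(G_0)\otimes\Ot$ for a finitely generated group $G_0=V\rtimes H$. By Theorem \ref{obstruction} and Lemma \ref{gnw}(3), $C^*_r(G_0)$ does not have good nuclear witnesses. The same is then true of $C^*_r(G)$ for every group $G$ containing $G_0$.

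We check that $G_0$ can be taken to be recursively presented. The graph $\Omega$ of Subsection \ref{example} is computable. In Subsection \ref{reduction}, let the $E_i$ run through the subsets of $\Omega$ defined by finite systems of strict or weak rational linear inequalities in $(\hat x,\hat y)$. The closed span of their indicator functions contains the characters $u(v,w,1)$ and the functions $\tilde f$. We obtain a computable layered system, and hence a computable graph $\Theta$. By the remark at the end of Appendix \ref{app}, the colouring and the maps $\chi_x$ can be chosen computably as well. Thus $H$ is recursively presented.

The module $V$ is the quotient of $(\bigoplus_H\widehat W)\oplus\F_2$ by the relations that express, through the charts, the finitely supported affine identities satisfied by all codewords. Each such identity involves finitely many coordinates of $z$, so these relations can be enumerated. Hence $G_0$ is recursively presented.

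By Higman's theorem \cite{Hi}, $G_0$ embeds into a finitely presented group $G_1$. Put $G:=G_1*\Z$. By \cite{PS}, $C^*_r(G)$ is simple and has a unique tracial state. A nonzero $*$-homomorphism on $C^*_r(G)$ is therefore injective, and the remaining assertions follow from Lemma \ref{gnw}(2).
\end{proof}

In the terminology of \cite{GoS}, a \emph{condition} is a finite set of strict quantifier-free inequalities.

\begin{cor}
For $G$ as in Theorem \ref{main}, some condition is satisfied in $C^*_r(G)$ but in no exact C$^*$-algebra. In particular, $C^*_r(G)$ is not elementarily equivalent to an exact C$^*$-algebra.
\end{cor}

\begin{proof}
Otherwise $C^*_r(G)$ would embed into an ultraproduct of exact C$^*$-algebras satisfying larger and larger conditions.
\end{proof}

We do not know whether our groups are sofic. A positive answer to the following question would show that soficity does not imply the existence of good nuclear witnesses, one of the implications asked about in \cite{GoS}.

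\begin{question}
Is there a sofic group $G$ such that $C^*_r(G)$ does not have good nuclear witnesses?
\end{question}

The spectral gap in Proposition \ref{projection} is proved only for the reduced norm. Our argument therefore leaves open the following.

\begin{question}
Does every countable group embed into the unitary group of $\Ot^\omega$?
\end{question}

\appendix

\section{Labels and codes}\label{app}

We keep the notation of Subsection \ref{graph}.

\begin{proof}[Proof of Lemma \ref{labels}]
There are at most $n^{a'}$ vertices of level $n$. So there is an integer $c_0$, independent of $n_0$, such that for every $k\geq1$ at most $c_0^k$ vertices $x$ satisfy $r(x)\leq k+2$. Put $c_1:=2\nu c_0$ and $Q:=(9c_1)^9$.

A \emph{critical pair of length $k$} is a pair of reduced paths $\gamma,\gamma'$ of length $k$ that read the same word of types and start at distinct vertices $x,x'$ with $k=r(x)\leq r(x')$. Any violation of the lemma gives, after truncating and possibly exchanging the two paths, a critical pair with equal labels. It is therefore enough to give the two paths in every critical pair different sequences of colours.

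Let $e_i$ and $e_i'$ be the $i$th edges of a critical pair. Neither path repeats an edge, by Lemma \ref{girth}(1). Also $e_i\neq e_i'$, since a path is determined by its word of types together with its $i$th edge. Define the \emph{rank} of an edge to be the value of $r$ at its origin. By Lemma \ref{girth}(2), the larger of the ranks of $e_i$ and $e_i'$ is within $1$ of $r(x')$. So it takes some value $l$ for at least $k/3$ indices $i$. Each set $\{e_i,e_i'\}$ meets at most two of the others. Among these indices we can thus choose a set $I$ with $|I|\geq k/9$ for which the sets $\{e_i,e_i'\}$ are disjoint. Fix such $l$ and $I$ for each critical pair, and call $l$ its \emph{stage}. Say that the pair is \emph{bad} if $e_i$ and $e_i'$ have the same colour for all $i\in I$.

We colour the edges one rank at a time. Suppose that the edges of rank less than $l$ have been coloured, and colour the finitely many edges of rank $l$ independently and uniformly. There are finitely many pairs of stage $l$. One of length $k$ is bad with probability at most $Q^{-k/9}=(9c_1)^{-k}$, and this event depends on at most $2k$ of the new colours.

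An edge $e$ of rank $l$ lies on at most $c_1^k$ pairs of stage $l$ and length $k$. To see this, note that there are at most $\nu^k$ words of types and $2k$ positions for $e$, and that these choices determine one of the two paths. The other path is determined by its initial vertex, at which $r$ is at most $k+2$. This is clear if $e$ lies on $\gamma'$. If $e$ lies on $\gamma$, then $l\leq k+1$ and $r(x')\leq l+1$. The count is thus at most $2k\nu^kc_0^k\leq c_1^k$.

Give the event that a pair of length $k$ is bad the weight $(4c_1)^{-k}$. The weights of the events that depend on a given edge sum to at most $\sum_{k\geq1}4^{-k}=1/3$. Since
$$(9c_1)^{-k}=(4c_1)^{-k}(2/3)^{2k},$$
the hypothesis of the general Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} holds. So the edges of rank $l$ can be coloured in such a way that no pair of stage $l$ is bad. Induction on $l$ completes the proof.
\end{proof}

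\begin{proof}[Proof of Lemma \ref{codes}]
Choose the linear maps $\chi_x:\F_2^n\to W$ independently and uniformly. We bound the expected number of failures at level $n$.

By Lemma \ref{girth}(2), condition (1) at a vertex of level $n$ asks that a uniformly random linear map from $\F_2^{\lfloor n/2\rfloor}$ to a space with at most $|W|^{\sqrt n}$ elements be surjective. A given nonzero functional annihilates the image with probability $2^{-\lfloor n/2\rfloor}$. So the condition fails with probability at most $|W|^{\sqrt n}2^{-\lfloor n/2\rfloor}$.

For condition (2), fix a nonzero $z\in\F_2^n$ and $\beta\in\F_2$. The values $\st_\beta(x)+\chi_x(z)$ at the vertices of level $n$ are independent and uniform in $W$. On a given set of $n$ vertices they all lie in $\cS$ with probability at most $(4D^2)^{-n}$. Traversing a spanning tree shows that a vertex lies in at most $D^{2n}$ connected sets of $n$ vertices of its cluster. There are fewer than $2^{n+1}$ choices of $(z,\beta)$.

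The expected total number of failures is therefore at most
$$\sum_{n\geq n_0}n^{a'}\big(|W|^{\sqrt n}\,2^{-\lfloor n/2\rfloor}+2^{1-n}\big).$$
Neither $a'$ nor $W$ depends on $n_0$, so this is less than $1$ when $n_0$ is large.
\end{proof}

\begin{rmk}
If $\Theta$ is computable level by level, both choices can be made computably. For the colouring, each stage is a finite search that succeeds whatever the earlier choices were. For the codes, each failure event involves finitely many of the $\chi_x$, and each $\chi_x$ is involved in finitely many events. By the displayed tail bound, the expected number of failures conditional on finitely many choices is a computable real number, uniformly in those choices. We may therefore fix the $\chi_x$ one at a time, keeping this expectation below $1$. No failure then occurs.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

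\bibitem{ACGH} G. Arzhantseva, C. Cashen, D. Gruber, and D. Hume, \emph{Negative curvature in graphical small cancellation groups}, Groups Geom. Dyn. \textbf{13} (2019), 579--632.

\bibitem{AD} G. Arzhantseva and C. Dru\c tu, \emph{Geometry of infinitely presented small cancellation groups, rapid decay and quasi-homomorphisms}, arXiv:1212.5280.

\bibitem{Au} T. Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. Lond. Math. Soc. \textbf{107} (2013), 1424--1448.

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Expansion and random walks in $\SL_d(\Z/p^n\Z)$: I}, J. Eur. Math. Soc. \textbf{10} (2008), 987--1011.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C$^*$-Algebras and Finite-Dimensional Approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{dC} Y. de Cornulier, \emph{Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group}, Proc. Amer. Math. Soc. \textbf{135} (2007), 951--959.

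\bibitem{GoS} I. Goldbring and T. Sinclair, \emph{On Kirchberg's embedding problem}, J. Funct. Anal. \textbf{269} (2015), 155--198.

\bibitem{Gr} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem{GrS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018), 2501--2552. Numbering as in arXiv:1408.4488.

\bibitem{Hi} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem{HLS} N. Higson, V. Lafforgue, and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact C$^*$-algebras in the Cuntz algebra $\Ot$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

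\bibitem{O1} OpenAI, \emph{An explicit obstruction to nuclear norm-ultrapower embeddings}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

\bibitem{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{PS} W. Paschke and N. Salinas, \emph{C$^*$-algebras associated with free products of groups}, Pacific J. Math. \textbf{82} (1979), 211--221.

\bibitem{Wa} S. Wassermann, \emph{C$^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. \textbf{134} (1991), 423--431.

\bibitem{Yu} G. Yu, \emph{Projections in reduced group C$^*$-algebras with prescribed trace values in $(0,1)$}, arXiv:2610.35674.

\end{thebibliography}

\end{document}
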